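\documentclass[reqno,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{The uniqueness threshold of the anti-ferromagnetic Potts model on $\Z^d$ agrees with that of the $2d$-regular tree to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the anti-ferromagnetic $q$-state Potts model on $\Z^d$ with edge interaction parameter $w\in(0,1)$ has a unique Gibbs measure if $w>1-q/(2d)$, and more than one if $w<1-q/(2d)-C(q/d)^3$, where $C$ is an absolute constant. The exponent $3$ cannot be increased. We also show that, as $d\to\infty$, the threshold of the $2d$-regular tree gives the phase boundary for all $q$ and all positive temperatures simultaneously.
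\end{abstract}

\section{Introduction}

Let $q\ge2$ be an integer and let $w\in(0,1)$. The \emph{anti-ferromagnetic Potts model} on a finite graph $(V,E)$ gives each map $\sigma:V\to[q]$ a probability proportional to $w^{m(\sigma)}$, where $m(\sigma)$ counts the monochromatic edges. Its inverse temperature is $K=-\log w$. On an infinite graph, a \emph{Gibbs measure} is a probability measure on $[q]^V$ under which the colors in any finite set, given all other colors, are distributed according to these weights. At least one exists, and a \emph{phase transition} is a change from one Gibbs measure to several~\cite{Geo}.

On the $\Delta$-regular tree the Gibbs measure is unique exactly when $w\ge1-q/\Delta$. Bencs, de Boer, Buys and Regts~\cite{BBBR} proved this for $q\ge5$ and large $\Delta$, and Wu, Xu and Yang~\cite{WXY} proved it for all $q$ and $\Delta$. In statistical physics the tree is an approximation to a lattice of the same degree, and the problem behind these results is to locate the critical temperature of the lattice itself. We study this problem on $\Z^d$, where $\Delta=2d$.

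Dobrushin's criterion gives uniqueness for $w>1-q/(2\Delta)$, cf.~\cite{SS,BBBR}. Closer to the tree threshold, Boban et al.~\cite{Bob} proved rapid mixing of the Glauber dynamics for fixed $w$, $q\ge(1+\delta)(1-w)\Delta$ and large $\Delta$, and Mizgerd~\cite{Miz} proved it for proper colorings with $q\ge\Delta+2$.

The published results on non-uniqueness are much further from the tree. Koteck\'y~\cite{Kot} predicted an ordered phase for $q=3$. In high dimensions it was established at zero temperature in~\cite{Pel,GKRS}, and at low temperature by Feldheim and Spinka~\cite{FS}. Peled and Spinka~\cite{PS} allow $q$ up to a small power of $d$, and $K$ down to $d^{-1/4}$ times a polynomial in $q$ and $\log d$. The tree predicts a transition at $K\approx q/(2d)$. Our main result confirms this prediction, together with its next term.

\begin{main}
There is an absolute constant $C$ such that the following holds for the anti-ferromagnetic Potts model on $\Z^d$, for all $d\ge1$, $q\ge2$ and $w\in(0,1)$.
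\begin{enumerate}
\item[(i)] If $w>1-\frac q{2d}$, there is a unique Gibbs measure.
\item[(ii)] If $w<1-\frac q{2d}-C\big(\frac qd\big)^3$, there is more than one Gibbs measure.
\item[(iii)] For every $\varepsilon>0$ there is $d_0$, depending only on $\varepsilon$, such that there is more than one Gibbs measure whenever $d\ge d_0$ and $w\le1-(1+\varepsilon)\frac q{2d}$.
\end{enumerate}
\end{main}

Thus for fixed $q$ every passage between uniqueness and non-uniqueness takes place at
\[
K=\frac q{2d}+\frac{q^2}{8d^2}+O(d^{-3}).
\]
When $q^2\le d/(4C)$, it takes place between the thresholds of the regular trees of degrees $2d-1$ and $2d$. Part (iii) is needed only when $q$ is proportional to $d$.

\subsection{Comparison with the Ising model}
For $q=2$ the model is equivalent to the Ising ferromagnet, and (i) and (ii) follow from Fisher's self-avoiding walk bound~\cite{Fis} and the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}. Fisher's bound and Kesten's expansion of the connective constant~\cite{Kes} give uniqueness up to $1-w=1/d+1/(4d^3)+O(d^{-4})$. So the exponent in (ii) is optimal.

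For $q\ge3$ neither argument applies. The correlation inequalities of the Ising model are not available. Neither is reflection positivity across planes that bisect edges, on which~\cite{FSS} and the mean-field bounds of~\cite{BC} rest.

\subsection{Approach}
Every nearest-neighbor model with a symmetric interaction is reflection positive across the coordinate and diagonal planes that pass through \emph{vertices}. Assuming uniqueness, we use both kinds of plane to show that translates of an observable in different directions are almost orthogonal. Reflections of both kinds go back to~\cite{FILS}, and Aizenman and Duminil-Copin~\cite{ADC} combined their spectral representations to control the two-point function of ferromagnets. Lemma~\ref{lem:ir} below is a bound of this type, and we claim no novelty for its mechanism.

We then subtract from the color of each vertex its conditional expectation. The resulting \emph{residuals} are uncorrelated unless the vertices are adjacent, so the correlation along an edge is at most $1/\Delta$. Almost orthogonality lets us compute this correlation to second order, and below the stated threshold the answer exceeds $1/\Delta$.

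Part (i) rests on a three-color inequality of Mizgerd~\cite{Miz}. What we add there is a transfer from proper colorings to positive temperature that loses nothing.

\subsection*{Organization}
Section~\ref{sec:outline} states four propositions and derives the main theorem from them. They are proved in Sections~\ref{sec:orth}, \ref{sec:res} and~\ref{sec:poin}.

\section{Preliminaries, setup and proof outline}\label{sec:outline}

\subsection{Reformulation of the main result}
Throughout we write
\[
\Delta=2d,\qquad \beta=1-w,\qquad \alpha=\Delta\beta/q,
\]
so that the tree threshold is $\alpha=1$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ are absolute, and $C$ may change from line to line.

\begin{theorem}\label{thm:main}
There are absolute constants $\alpha_0$ and $C$ such that the following holds.
\begin{enumerate}
\item[(a)] If $\alpha<1$, the Gibbs measure on $\Z^d$ is unique.
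\item[(b)] If it is unique, then $\alpha\le\alpha_0$ and $\alpha\le1+C\beta^2$.
\item[(c)] If it is unique and $d\ge d_0(\varepsilon)$, then $\alpha<1+\varepsilon$.
\end{enumerate}
\end{theorem}

Parts (a) and (c) restate (i) and (iii). Under uniqueness, (b) gives $\beta\le\alpha_0q/\Delta$ and hence $\beta\le q/\Delta+C\alpha_0^2(q/\Delta)^3$, which proves (ii).

\subsection{Reflections and residuals}
In this subsection, and in Sections~\ref{sec:orth} and~\ref{sec:res}, we assume that there is a unique Gibbs measure $\mu$. It is then invariant under lattice automorphisms and color permutations, and it is the limit of the measures on large boxes. It is also tail trivial, so the covariance of a local function $f$ and its translate $\tau_xf$ tends to $0$ as $x\to\infty$~\cite{Geo}. We write $\|\cdot\|$ for the norm of $L^2(\mu)$, and $|\cdot|$ and $\ip\cdot\cdot$ for the Euclidean norm and inner product of vectors and of matrices.

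Let $r$ be one of the vectors $e_i$ or $e_i\pm e_j$ with $i\ne j$, and let $\theta$ be the reflection in the plane $r^\perp$. No edge joins the two open sides of this plane. In a box centered at the origin, the two sides are therefore independent given the colors on the plane, and their conditional laws are mirror images. Passing to the limit gives \emph{reflection positivity}: the form
\begin{equation}\label{eq:rp}
(f,g)\mapsto\E[\theta f\cdot g]
\end{equation}
is symmetric and positive semidefinite on the local functions of the colors in $\{x:\ip xr\ge0\}$.

Let $\chi_1,\dots,\chi_q$ be the standard basis of $\R^q$, and for a probability vector $x$ put $\bar x=x-\one/q$. Let $n_v(a)$ be the number of neighbors of $v$ with color $a$, and define
\[
z_v=\frac1q\sum_a w^{n_v(a)},\qquad p_v(a)=\frac{w^{n_v(a)}}{qz_v},\qquad X_v=\chi_{\sigma(v)},\qquad \varphi_v=X_v-p_v .
\]
The \emph{residual} $\varphi_v$ has mean zero given the colors of all vertices other than $v$.

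\begin{lemma}\label{lem:gram}
Let $\psi$ be a bounded function and put $\tilde\varphi_v=\psi(z_v)\varphi_v$. If $u,v$ are distinct and non-adjacent, then $\E\ip{\tilde\varphi_u}{\tilde\varphi_v}=0$. If they are adjacent, then
$\Delta\,|\E\ip{\tilde\varphi_u}{\tilde\varphi_v}|\le\E|\tilde\varphi_v|^2$.
\end{lemma}
\begin{proof}
In the first case neither $\tilde\varphi_u$ nor $z_v$ depends on $\sigma(v)$. For the second, expand $\E|\sum_v\pm\tilde\varphi_v|^2\ge0$ over a large box, once with constant signs and once with alternating signs, and divide by the volume.
\end{proof}

\begin{lemma}\label{lem:z}
We have $\E\log z_v\ge-2\log3$.
\end{lemma}
\begin{proof}
Consider the model on a box $\Lambda$, with partition function $Z$ and with $z_v$ computed inside $\Lambda$. Using disjoint sets of colors on even and odd vertices gives $Z\ge\lfloor q/2\rfloor^{|\Lambda|}\ge(q/3)^{|\Lambda|}$. A coloring of the odd vertices has probability $Z^{-1}\prod_{v\text{ even}}qz_v$, and the entropy of this distribution is at most $\log q$ per odd vertex. Hence $\sum_{v\text{ even}}\E\log z_v\ge-|\Lambda|\log3$. Now let the box grow. The terms are bounded, and by uniqueness they converge to their value under $\mu$ as the distance from $v$ to the boundary grows.
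\end{proof}

\subsection{Four propositions}
For $J\subseteq[d]$, let $\Z^J$ be the sublattice spanned by the $e_j$ with $j\in J$. In particular $\Z^\emptyset=\{0\}$.

\begin{prop}\label{prop:orth}
Suppose the Gibbs measure is unique. Let $I,J\subseteq[d]$ be disjoint and let $f$ be a local function of the colors in $\Z^J$ with $\E f=0$. Then
\[
\Big\|\sum_{i\in I}(\tau_{e_i}f+\tau_{-e_i}f)\Big\|^2\le C|I|\,\|f\|^2 .
\]
\end{prop}

\begin{prop}\label{prop:weak}
For every $\alpha_0$ there are $\beta_0>0$ and $C$ such that, if the Gibbs measure is unique, $1\le\alpha\le\alpha_0$ and $\beta\le\beta_0$, then $\alpha\le1+C\beta^2$.
\end{prop}

\begin{prop}\label{prop:many}
For all $\varepsilon,\gamma>0$ there is $d_0$ such that, if the Gibbs measure is unique, $d\ge d_0$ and $q\ge\gamma d$, then $\alpha<1+\varepsilon$.
\end{prop}

Let $\sigma^{v,a}$ denote $\sigma$ with the color of $v$ replaced by $a$.

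\begin{prop}\label{prop:poin}
If $\alpha<1$, there is $C_*=C_*(d,q,w)$ such that the model on any finite $\Lambda\subset\Z^d$, with any fixed colors outside $\Lambda$, satisfies
\[
\Var f\le C_*\sum_{v\in\Lambda}\sum_{a\in[q]}\E\big(f(\sigma^{v,a})-f(\sigma)\big)^2\qquad\text{for all }f.
\]
\end{prop}

\subsection{A proof of Theorem~\ref{thm:main}}
We use the following theorem of Stroock and Zegarli\'nski~\cite{SZ}. For a translation invariant interaction of finite range on $\Z^d$ with finitely many spin values, a Poincar\'e inequality for the Glauber dynamics that is uniform in the finite set and the boundary condition implies the Dobrushin--Shlosman mixing condition, and in particular uniqueness. So Proposition~\ref{prop:poin} gives (a).

Now suppose the Gibbs measure is unique. By color symmetry, Jensen's inequality and Lemma~\ref{lem:z}, we have $\E w^{n_0(a)}=\E z_0\ge1/9$. The mean of $n_0(a)$ is $2d/q$. Its variance is at most $Cd/q$, by Proposition~\ref{prop:orth} with $f=\bar X_0(a)$. Chebyshev's inequality gives
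\[
\tfrac19\le w^{d/q}+\Pr[n_0(a)\le d/q]\le e^{-\alpha/2}+Cq/d\le e^{-\alpha/2}+2C/\alpha .
\]
Hence $\alpha\le\alpha_0$ for an absolute constant $\alpha_0$. The second bound in (b) is trivial if $\alpha<1$. Otherwise it follows from Proposition~\ref{prop:weak} when $\beta\le\beta_0$, and from $\alpha\le\alpha_0$ when $\beta>\beta_0$.

Finally, if $\alpha\ge1+\varepsilon$, then (b) gives $\beta\ge\sqrt{\varepsilon/C}$. So $q=2d\beta/\alpha\ge\gamma d$ for some $\gamma=\gamma(\varepsilon)>0$. Proposition~\ref{prop:many} rules this out for large $d$, which proves (c). \qed

\section{Almost orthogonality of translates}\label{sec:orth}

This section proves Proposition~\ref{prop:orth}. We first show that an observable cannot be close to its own translate.

\begin{lemma}\label{lem:ir}
Let $d\ge3$ and $J\subseteq\{4,\dots,d\}$, and let $f$ be a local function of the colors in $\Z^J$ with $\E f=0$. Then
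\[
\|f\|^2\le C\big(\|f\|^2-\E[f\cdot\tau_{2e_1}f]\big).
\]
\end{lemma}
\begin{proof}
For $x\in\Z^3$ put $G(x)=\E[f\cdot\tau_xf]$. Then $G(x)=\int e^{i\ip kx}\,d\nu(k)$ for a measure $\nu$ of mass $G(0)$ on $(\R/2\pi\Z)^3$. This measure is invariant under signed permutations of the coordinates, and it has no atoms because $G(x)\to0$.

Let $r\in\Z^3$ and $\theta$ be as in~\eqref{eq:rp}. Put $\rho=2r/|r|^2\in\Z^3$ and $D_r(k)=\frac12(1-\cos\ip k\rho)$. We claim that
\begin{equation}\label{eq:shift}
\int_UD_r\,d\nu\le4\,\nu(U+sr)\qquad\text{for every Borel set $U$ and every }s\in\R.
\end{equation}
The set $H=\{x\in\Z^3:\ip xr\ge0\}$ is a semigroup with involution $x^*=-\theta x$. By~\eqref{eq:rp}, the kernel $G(x^*+y)=\E[\theta(\tau_xf)\cdot\tau_yf]$ is positive semidefinite on $H$. The Lindahl--Maserick theorem~\cite[Theorem 4.2.8]{BCR} says that a bounded function with this property is the integral, against a positive measure, of bounded multiplicative functions $\omega$ on $H$ with $\omega(0)=1$ and $\omega(x^*)=\overline{\omega(x)}$.

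Choose $x_0$ with $\ip{x_0}r=1$. Then $H$ is the direct sum of the group $\Z^3\cap r^\perp$ and $\Z_{\ge0}x_0$. So $\omega(x)=\lambda^{\ip xr}e^{i\ip\kappa x}$ for some $\kappa$ and some $\lambda\in[0,1]$. Since $x_0+x_0^*=\rho$, we have $e^{i\ip\kappa\rho}=1$ if $\lambda>0$. If $\lambda=0$ we can arrange this by adding a multiple of $r$ to $\kappa$. Thus $\nu$ is a mixture of the laws of $\kappa+tr$, where either $t=0$ (if $\lambda=1$) or $t$ has density
\[
P_\lambda(t)=\frac1{2\pi}\cdot\frac{1-\lambda^2}{1+\lambda^2-2\lambda\cos t}.
\]
Here $D_r(\kappa+tr)=\sin^2t$. The last denominator lies between $\sin^2t$ and $4$, so $\sin^2t\cdot P_\lambda(t)\le4P_\lambda(t+s)$. This proves~\eqref{eq:shift}.

Let $Q$ be the set of $k$ all of whose coordinates are within $1/10$ of $\pi\Z$. Let $U\subseteq Q+\frac\pi2e_1$ and $s\in[-\frac1{10},\frac1{10}]^3$. We shift $U$ successively by $s_1e_1$, $s_2(e_1+e_2)$ and $s_3(e_1+e_3)$. Before each shift the relevant $D_r$ is at least $1/4$ on the current set, so~\eqref{eq:shift} gives
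\[
\nu(U)\le16^3\,\nu\big(U+s_1e_1+s_2(e_1+e_2)+s_3(e_1+e_3)\big).
\]
Averaging over $s$ gives $\nu(U)\le C|U|G(0)$, where $|U|$ is Lebesgue measure.

For $U\subseteq Q$, one more use of~\eqref{eq:shift}, with $r=e_1$ and $s=\pi/2$, now gives $\int_U\sin^2k_1\,d\nu\le C|U|G(0)$. By symmetry the same holds for $D(k)=\sum_{j=1}^3\sin^2k_j$. The eight zeros of $D$ carry no mass, so for small $\delta$
\[
\nu(D\le\delta^2)\le CG(0)\int_{D\le\delta^2}\frac{dk}{D(k)}\le C\delta\,G(0).
\]
Fix an absolute $\delta$ that makes this at most $G(0)/2$. Then
\[
G(0)\le2\delta^{-2}\int D\,d\nu=3\delta^{-2}\big(G(0)-G(2e_1)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orth}]
The statement is trivial for $|I|\le4$, so let $I=\{1,\dots,n\}$ with $n\ge5$. The function $G(x)=\E[f\cdot\tau_xf]$ on $\Z^I$ is invariant under signed permutations. Write $g_0,g_2,g_{11},g_{211}$ for its values at $0$, $2e_1$, $e_1+e_2$ and $2e_1+e_2+e_3$. All are at most $g_0$ in absolute value. With $m=n-3$, put
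\[
S=\frac1m\sum_{j=4}^n\tau_{e_j}f,\qquad\text{so that}\qquad\|S\|^2=g_{11}+\frac{g_0-g_{11}}m .
\]

First apply~\eqref{eq:rp} with $r=e_1$ to $\tau_{e_1}f-S$. This gives $g_2-2g_{11}+\|S\|^2\ge0$, and hence
\begin{equation}\label{eq:axis}
g_{11}-g_2\le2g_0/m .
\end{equation}
Next take $r=e_1-e_2$, $h=\tau_{e_1}f-\tau_{-e_2}f$ and $S'=\tau_{-e_1-e_2}S$. Then $\theta S'=S'$ and
\[
\E[\theta h\cdot h]=2(g_{11}-g_2),\qquad\E[\theta S'\cdot h]=g_{211}-g_{11}.
\]
The Cauchy--Schwarz inequality for the form~\eqref{eq:rp}, together with~\eqref{eq:axis}, gives $g_{11}-g_{211}\le2\|S\|\sqrt{g_0/m}$.

Finally, $\E[S\cdot\tau_{2e_1}S]=g_{211}+(g_2-g_{211})/m$, and Lemma~\ref{lem:ir} applies to $S$. Therefore
\[
\|S\|^2\le C\big(2\|S\|\sqrt{g_0/m}+4g_0/m\big).
\]
It follows that $g_{11}\le\|S\|^2\le Cg_0/n$. The squared norm in the proposition equals $2n(g_0+g_2)+4n(n-1)g_{11}$, which is at most $Cng_0$.
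\end{proof}

\section{The correlation of adjacent residuals}\label{sec:res}

This section proves Propositions~\ref{prop:weak} and~\ref{prop:many}. Both use the same computation on a single edge.

\subsection{A single edge}
Fix an edge $uv$. Let $x$ and $y$ be the vectors $p_u$ and $p_v$ computed with this edge deleted. Given all other colors,
\begin{equation}\label{eq:pair}
\Pr[\sigma(u)=a,\sigma(v)=b]=x_ay_b(1-\beta\delta_{ab})/N,\qquad N=1-\beta\ip xy .
\end{equation}
Let $B(x,y)$ be the conditional expectation of $\ip{\varphi_u}{\varphi_v}$. Put $M_x=\diag(x)-xx^{\mathsf T}$. This matrix is positive semidefinite, annihilates $\one$, and has operator norm at most $\max_ax_a$.

\begin{lemma}\label{lem:edge}
Suppose all entries of $x$ and $y$ are at most $\min\{A/q,1/(2\beta)\}$. Then
\[
B(x,y)=\frac\beta{1-\beta/q}\ip{M_x}{M_y}+O_A\Big(\frac{\beta^2}q\big(|\bar x|^2+|\bar y|^2\big)+\frac{\beta^3}{q^3}\Big).
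\]
\end{lemma}
\begin{proof}
When $\sigma(u)=a$ and $\sigma(v)=b$ we have
\begin{equation}\label{eq:cav}
p_u=x-\frac{\beta x_b}{1-\beta x_b}(\chi_b-x),\qquad p_v=y-\frac{\beta y_a}{1-\beta y_a}(\chi_a-y).
\end{equation}
Since $\varphi_u$ has mean zero given $b$, we can drop $\chi_b-y$ from $\varphi_v$. So $B(x,y)$ is the mean of
\[
\frac{\beta y_a}{1-\beta y_a}\Big\langle(\chi_a-x)+\frac{\beta x_b}{1-\beta x_b}(\chi_b-x),\ \chi_a-y\Big\rangle .
\]
The color $a$ has probability $x_a(1-\beta y_a)/N$, so the first summand contributes
\[
\frac\beta N\sum_ax_ay_a\ip{\chi_a-x}{\chi_a-y}=\frac\beta N\ip{M_x}{M_y}.
\]
Here $N=1-\beta/q-\beta\ip{\bar x}{\bar y}\ge1/2$ and $0\le\ip{M_x}{M_y}\le A/q$. Replacing $N$ by $1-\beta/q$ therefore costs no more than the stated error.

In the second summand, the term $\beta\delta_{ab}$ of~\eqref{eq:pair} contributes $O_A(\beta^3/q^3)$. The rest equals $\beta^2\ip{M_xt}{M_yt'}/N$, where $t_b=y_b/(1-\beta x_b)$ and $t'_a=x_a/(1-\beta y_a)$. Both $t$ and $t'$ are within $O(|\bar x|+|\bar y|)$ of a multiple of $\one$, so this too lies within the error.
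\end{proof}

\subsection{The local fields}
In this subsection and the next we assume $1\le\alpha\le\alpha_0$ and $\beta\le\beta_0\le1/2$, and constants may depend on $\alpha_0$. Then $\beta\le K\le\beta+\beta^2$. Also $1/d\le\beta$, so $d$ is large when $\beta_0$ is small.

\begin{lemma}\label{lem:fields}
Put $\xi_v=K\sum_{z\sim v}\varphi_z$. If $\beta_0$ is small enough, then $p_v(a)\le C/q$ for all $a$, and
\[
\E|\bar p_v|^4\le C\beta^2/q^2,\qquad\E|\bar p_v+\xi_v/q|^2\le C\beta^2/q .
\]
\end{lemma}
\begin{proof}
Let $h_v=K\sum_{z\sim v}\bar X_z$ and $m_v=|h_v|^2/q$, so that $p_v(a)$ is proportional to $e^{-h_v(a)}$. The entries of $h_v$ sum to zero and are at least $-2\alpha_0$. Hence $1\le\frac1q\sum_ae^{-h_v(a)}\le1+Cm_v$. This gives $qp_v(a)\le C$ and
\begin{equation}\label{eq:taylor}
|q\bar p_v(a)+h_v(a)|\le C\big(h_v(a)^2+m_v\big),\qquad(q\bar p_v(a))^2\le C\big(h_v(a)^2+m_v\big).
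\end{equation}

Fix $a$, and put $Y=\frac1\Delta\sum_{z\sim0}h_z(a)^2$. By color symmetry $\|\frac1\Delta\sum_{z\sim0}m_z\|\le\|Y\|$. For $J\subseteq[d]$, let $h_v^J$ be the part of $h_v(a)$ that comes from the neighbors $v\pm e_j$ with $j\in J$. Proposition~\ref{prop:orth} gives
\begin{equation}\label{eq:second}
\E(h_0^J)^2\le CK^2d/q\le C\beta .
\end{equation}
Write $h_0^J=K\sum_z\varphi_z(a)+K\sum_z\bar p_z(a)$, summing over these neighbors. Given the colors of the even vertices, the $\varphi_z(a)$ are independent, centered, bounded by $1$, and have variance at most $C/q$. So the first term has fourth moment at most $C\beta^2$. By~\eqref{eq:taylor} and Cauchy--Schwarz, the square of the second term is at most $C(Y+\frac1\Delta\sum_{z\sim0}m_z)$. Thus
\begin{equation}\label{eq:fourth}
\|(h_0^J)^2\|\le C(\beta+\|Y\|)\qquad\text{for all }J .
\end{equation}

To bound $Y$ we separate the directions at random. Let $J$ be a uniformly random subset of $[d]$. For $z=\pm e_i$ we have
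\begin{equation}\label{eq:split}
h_z(a)=h_z^{\{i\}}+4\,\E_J\big[1_{i\notin J}\,h_z^J\big],\qquad|h_z^{\{i\}}|\le2K.
\end{equation}
Put $A_J=\frac1\Delta\sum_{i\notin J}(\tau_{e_i}+\tau_{-e_i})$. By Proposition~\ref{prop:orth}, $\|A_Jf\|\le|\E f|+Cd^{-1/2}\|f\|$ for every local function $f$ of the colors in $\Z^J$. Squaring~\eqref{eq:split} and using Jensen's inequality, \eqref{eq:second} and~\eqref{eq:fourth}, we get
\[
\|Y\|\le8K^2+32\max_J\|A_J(h_0^J)^2\|\le C\beta+Cd^{-1/2}\|Y\| .
\]
For small $\beta_0$ this gives $\|Y\|\le C\beta$. Then~\eqref{eq:fourth} gives $\|h_0(a)^2\|\le C\beta$ and $\|m_0\|\le C\beta$. Since $|\bar p_0|^2\le Cm_0/q$ by~\eqref{eq:taylor}, the first moment bound follows.

Averaging~\eqref{eq:split} without squaring gives
\[
\Big\|\frac1\Delta\sum_{z\sim0}h_z(a)\Big\|\le2K+4\max_J\|A_Jh_0^J\|\le2K+C\sqrt{\beta/d}\le C\beta.
\]
By~\eqref{eq:taylor}, the difference $h_0(a)-\xi_0(a)=K\sum_{z\sim0}\bar p_z(a)$ therefore has norm at most $C\beta$. Using~\eqref{eq:taylor} once more, $\|q\bar p_0(a)+\xi_0(a)\|\le C\beta$. Squaring and summing over $a$ finishes the proof.
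\end{proof}

\subsection{Proof of Proposition~\ref{prop:weak}}
Put
\[
c=1-1/q,\qquad s=\E|\bar p_u|^2,\qquad s'=\E|\bar x|^2,\qquad t=\E|\varphi_u|^2=c-s,\qquad B=\E\ip{\varphi_u}{\varphi_v}.
\]
Lemma~\ref{lem:gram} says that $\Delta|B|\le t$. By Lemma~\ref{lem:fields}, $s\le C\beta/q$, so $t\ge1/4$ for small $\beta_0$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\Delta B\ge\alpha t-C\beta^2 .
\end{equation}

We have $x_a\le p_u(a)/w\le C/q$, and so $|x-p_u|\le C\beta/q$ by~\eqref{eq:cav}. Put $\xi'_u=\xi_u-K\varphi_v$ and $\xi'_v=\xi_v-K\varphi_u$. Lemma~\ref{lem:fields} gives
\begin{equation}\label{eq:x}
\E|\bar x|^4\le C\beta^2/q^2,\qquad\E|\bar x+\xi'_u/q|^2\le C\beta^2/q,
\end{equation}
and likewise for $y$. In particular $s'\le C\beta/q$.

\emph{Step 1: the two ends of the edge decouple.} Let $P$ be the orthogonal projection onto $\one^\perp$, and let $\Phi(h)=P\diag(h)P$. For $g,h\perp\one$ we have $\ip{\Phi(g)}{\Phi(h)}=(1-2/q)\ip gh$. Put
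\[
F_u=M_x-P/q=\Phi(\bar x)-\bar x\bar x^{\mathsf T},\qquad R_u=-\Phi(\xi'_u)/q,
\]
and define $F_v,R_v$ in the same way. By~\eqref{eq:x}, $\E|F_u-R_u|^2\le C\beta^2/q$.

The matrix $F_v$ does not depend on the color of any neighbor of $u$, while $R_u$ is linear in the residuals of such neighbors. Hence $\E\ip{R_u}{F_v}=0$, and similarly $\E\ip{F_u}{R_v}=0$. There are exactly $\Delta-2$ edges between the other neighbors of $u$ and the other neighbors of $v$. So Lemma~\ref{lem:gram} gives $|\E\ip{R_u}{R_v}|\le(K/q)^2\Delta|B|\le(K/q)^2$. Therefore
\[
\E\ip{F_u}{F_v}=\E\ip{F_u-R_u}{F_v-R_v}-\E\ip{R_u}{R_v}=O(\beta^2/q).
\]
Since $|P/q|^2=c/q$ and $\ip P{F_u}=\tr F_u=-|\bar x|^2$, we obtain $q\,\E\ip{M_x}{M_y}=c-2s'+O(\beta^2)$. Lemma~\ref{lem:edge} now gives
\begin{equation}\label{eq:step1}
\Delta B=\alpha\big(c+c\beta/q-2s'\big)+O(\beta^2).
\end{equation}

\emph{Step 2: comparing $s'$ with $s$.} Given the other colors, $p_u$ is the best predictor of $X_u$, so $t\le\E|X_u-x|^2$. Under~\eqref{eq:pair} the mean of $X_u$ is $x-\beta M_xy/N$. Hence
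\[
c-s\le\E|X_u-x|^2=c-s'+2\beta\,\E\big[\ip{\bar x}{M_x\bar y}/N\big]\le c-s'+C\beta^2,
\]
that is, $s'\le s+C\beta^2$.

\emph{Step 3: bounding $s$.} For $z\sim u$ we have $\E\ip{\bar p_u}{\varphi_z}=\E\ip{X_u-\varphi_u}{\varphi_z}=-B$. Also $\E|\xi_u|^2=K^2\Delta t$. Expanding the square in Lemma~\ref{lem:fields} gives
\[
s\le\frac Kq\Big(2\Delta B-\frac{K\Delta}q\,t\Big)+C\beta^2\le\frac Kq\,t+C\beta^2\le\frac{c\beta}q+C\beta^2,
\]
where we used $\Delta B\le t$ and $K\Delta/q\ge\alpha\ge1$.

By Steps 2 and 3, $c+c\beta/q-2s'\ge c-s-C\beta^2=t-C\beta^2$. Inserting this in~\eqref{eq:step1} proves~\eqref{eq:goal}. \qed

\subsection{Proof of Proposition~\ref{prop:many}}
Here $w$ may be close to $0$, so we discard the vertices at which $z_v$ is small. Choose $\delta\in(0,1)$ with $(1+\varepsilon)(1-\delta)^2>1$. Since $z_v\le1$, Lemma~\ref{lem:z} and Markov's inequality give $\eta=\eta(\varepsilon)>0$ with $\Pr[z_v<2\eta]\le\delta$. Let $\psi$ equal $0$ up to $\eta$, equal $1$ from $2\eta$ on, and be linear in between. Constants may now depend on $\varepsilon$ and $\gamma$.

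For a finite set $W$ of vertices, let $n^W(a)$ count its vertices of color $a$, and put
\[
z^W=\frac1q\sum_aw^{n^W(a)},\qquad Y^W(a)=\frac{\psi(z^W)}{z^W}\,w^{n^W(a)}\in[0,1/\eta].
\]
Deleting one vertex of $W$ increases $z^W$ by an amount in $[0,1/q]$, and changes $Y^W$ by $O(1)$ in the $\ell_1$ norm.

Let $u=0$ and $v=e_1$, and let $U$ and $W$ be their neighborhoods after the edge $uv$ is deleted. Condition on all colors except those of $u$ and $v$. We claim that the conditional mean of $\ip{\tilde\varphi_u}{\tilde\varphi_v}$ is
\begin{equation}\label{eq:trunc}
\beta q^{-2}\ip{Y^U}{Y^W}+O(q^{-2}).
\end{equation}
If $z^U\le\eta$ or $z^W\le\eta$, both inner products vanish. Otherwise all entries of $x,y,p_u,p_v$ are $O(1/q)$, so the conditional mean of $|\ip{\varphi_u}{\varphi_v}|$ is $O(1/q)$. Replacing $\psi(z_u)\psi(z_v)$ by $\psi(z^U)\psi(z^W)$ then costs $O(q^{-2})$. Moreover $B(x,y)=\beta\ip xy+O(q^{-2})$ by Lemma~\ref{lem:edge}. This proves~\eqref{eq:trunc}.

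Let $n=\lceil\sqrt d\rceil$, $W_0=\{\pm e_j:j>n\}$ and $f=Y^{W_0}(1)$. The sets $W_0$ and $W_0+e_1$ arise from $U$ and $W$ by deleting fewer than $2n$ vertices. By Lemma~\ref{lem:gram}, \eqref{eq:trunc} and color symmetry,
\[
1\ge\Delta\,\E\ip{\tilde\varphi_u}{\tilde\varphi_v}=\alpha\,\E[f\cdot\tau_{e_1}f]+O(d^{-1/2}).
\]
The covariance of $f$ with $\tau_{\pm e_i}f$ is the same for all $i\le n$, so by Proposition~\ref{prop:orth} it is $O(n^{-1/2})$. Also $\E f=\E\psi(z^{W_0})\ge\E\psi(z_0)\ge1-\delta$. As $\alpha\le2/\gamma$, we conclude that $\alpha(1-\delta)^2\le1+O(d^{-1/4})$. For large $d$ this forces $\alpha<1+\varepsilon$. \qed

\section{A Poincar\'e inequality up to the tree threshold}\label{sec:poin}

This section proves Proposition~\ref{prop:poin}. Let $E$ be the set of edges meeting $\Lambda$, and let $V$ be the set of their endpoints. Call the vertices of $V\setminus\Lambda$ \emph{marked}. Give the vertices masses in $[1,2]$ such that distinct sets $T$ have distinct total masses $m(T)$. For $b\in\R^V$ write $b(T)=\sum_{v\in T}b_v$.

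\subsection{Proper colorings}
Let $A\subseteq E$ and consider a uniformly random proper $q$-coloring of $(V,A)$. For a pair $\Gamma$ of colors, condition on the set $U$ of vertices with a color in $\Gamma$, and on the colors outside $U$. What remains is one independent uniform sign for each component of the graph induced on $U$. A function $f$ thus has Fourier coefficients $\hat f_\Gamma(S)$ on this cube of signs, indexed by sets $S$ of components.

Call a component \emph{movable} if it is a tree without marked vertices. Let $T_S$ be the lightest movable component in $S$, and let $m_S$ be its mass. If there is none, put $T_S=\emptyset$ and $m_S=\infty$. Let $L_\Gamma$ multiply $\hat f_\Gamma(S)$ by $1/m_S$, and put
\[
L^A=\sum_\Gamma L_\Gamma,\qquad\mathcal B_b(f)=\sum_\Gamma\sum_S\frac{b(T_S)}{m_S^2}\,\hat f_\Gamma(S)^2 .
\]

\begin{lemma}[Mizgerd]\label{lem:miz}
With $b^A_v=(q-\deg_Av)/2$, we have $\E(L^Af)^2\ge\E\,\mathcal B_{b^A}(f)$ for all $f$.
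\end{lemma}
\begin{proof}
For $q=3$ this is \cite[Proposition 2.4]{Miz}, which holds for every finite three-colorable graph, every set of marked vertices and all positive masses. For $q=2$ it is an equality, since $b^A(T)=1$ for a tree component $T$.

For $q>3$ we repeat the argument for \cite[Theorem 2.1]{Miz}. The operators of disjoint pairs commute and are positive semidefinite. So, summing over triples $\Theta$ of colors,
\[
\E(L^Af)^2\ge\sum_\Theta\E\Big(\sum_{\Gamma\subset\Theta}L_\Gamma f\Big)^2-(q-3)\sum_\Gamma\E(L_\Gamma f)^2 .
\]
Apply the case $q=3$ to the graph induced by the vertices with colors in $\Theta$. Suppose $T=T_S$ has $k_c$ edges to vertices of color $c\notin\Gamma$. The total coefficient of $\hat f_\Gamma(S)^2/m_S^2$ is then
\[
\sum_{c\notin\Gamma}\frac{|T|+2-k_c}2-(q-3)=\frac{q|T|-2(|T|-1)-\sum_ck_c}2=b^A(T).\qedhere
\]
\end{proof}

\subsection{Positive temperature}
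Let $\sigma$ follow the Potts model on $(V,E)$, with the colors of the marked vertices also random. Put each bichromatic edge into $A$ independently with probability $\beta$. The pair $(\sigma,A)$ has weight $\beta^{|A|}w^{|E\setminus A|}$ if $\sigma$ is proper on $A$, and weight $0$ otherwise. So given $A$, the coloring $\sigma$ is uniform among proper colorings. Define
\[
\mathcal Lf(\sigma)=\E[L^Af(\sigma)\mid\sigma].
\]
This operator is self-adjoint and positive semidefinite, and $\E[f\mathcal Lf]=\E\sum_{\Gamma,S}\hat f_\Gamma(S)^2/m_S$.

\begin{lemma}\label{lem:soft}
With $b_v=(q-\beta\deg_Ev)/2$, we have $\E(\mathcal Lf)^2\ge\E\,\mathcal B_b(f)$ for all $f$.
\end{lemma}
\begin{proof}
For a bichromatic edge $e$ put $r_e=L^{A\setminus e}f-L^{A\cup e}f$, and put $r_e=0$ otherwise. Lemma~\ref{lem:miz} and the Efron--Stein inequality give
\[
\E(\mathcal Lf)^2=\E(L^Af)^2-\E\Var(L^Af\mid\sigma)\ge\E\,\mathcal B_{b^A}(f)-\beta w\sum_e\E r_e^2 .
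\]
Since $b^A_v-b_v=\frac12\sum_{e\ni v}(\beta-1_{e\in A})$, it suffices to prove for each edge $e=uv$ that
\begin{equation}\label{eq:edge}
\beta w\,\E r_e^2\le\sum_\Gamma\E\sum_S\frac{(\beta-1_{e\in A})\,|T_S\cap e|}{2m_S^2}\,\hat f_\Gamma(S)^2 .
\end{equation}
Only the pair $\Gamma=\{\sigma(u),\sigma(v)\}$ contributes to $r_e$, and we charge $r_e^2$ to this pair. Fix $\Gamma$ and condition on $A\setminus e$, on $U$, and on the colors outside $U$. Below, components are taken with respect to $A\setminus e$.

\emph{Case 1: $e\not\subseteq U$.} Nothing is charged to $\Gamma$. If $e$ meets $U$, then it is bichromatic, lies in $A$ with probability $\beta$, and does not affect the cube. In either case the right side is zero.

\emph{Case 2: $u$ and $v$ lie in the same component $T$.} If they have the same color, nothing is charged and the right side is nonnegative, as $e\notin A$. Otherwise adding $e$ closes a cycle in $T$. The coefficient of $r_e$ at $S$ then vanishes unless $T_S=T$, when it is at most $|\hat f_\Gamma(S)|/m(T)$ in absolute value. The right side equals $\beta w\sum_{S:T_S=T}\hat f_\Gamma(S)^2/m(T)^2$, so Parseval's identity gives~\eqref{eq:edge}.

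\emph{Case 3: $u$ and $v$ lie in different components $T_1,T_2$.} Label the signs so that $e$ is bichromatic exactly when the signs of $T_1$ and $T_2$ agree. This half of the cube is the cube for $A\cup e$, in which $T=T_1\cup T_2$ is one component. We mark its data with primes. Up to a common factor, the events $e\notin A$, $e\in A$ and ``$e$ is bichromatic'' have probabilities $w$, $\beta/2$ and $1/2$. So~\eqref{eq:edge} becomes
\begin{equation}\label{eq:merge}
\sum_{S'}\hat r_e'(S')^2+\sum_{S':\,T_{S'}=T}\frac{\hat f'_\Gamma(S')^2}{m(T)^2}\le\sum_{S:\,T_S\in\{T_1,T_2\}}\frac{\hat f_\Gamma(S)^2}{m_S^2}.
\end{equation}
We prove this separately for each set $R$ of components other than $T_1,T_2$. Let $f_0,f_1,f_2,f_{12}$ be the coefficients of $f$ at $R$, $R\cup\{T_1\}$, $R\cup\{T_2\}$ and $R\cup\{T_1,T_2\}$. Then $\hat f'_\Gamma(R)=f_0+f_{12}$ and $\hat f'_\Gamma(R\cup\{T\})=f_1+f_2$. Put $m_i=m(T_i)$ if $T_i$ is movable and $m_i=\infty$ otherwise, and let $a_i=f_i/m_i$.

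The coefficient $\hat r'_e(R)$ equals $(1/\min(m_1,m_2)-1/m_R)_+f_{12}$. Its square is at most the term of $f_{12}$ on the right of~\eqref{eq:merge}.

If $m_1+m_2<m_R$, put $\lambda=m_1/(m_1+m_2)$. The set $R\cup\{T\}$ contributes
\[
\big((1-\lambda)a_1+\lambda a_2\big)^2+\big(\lambda a_1+(1-\lambda)a_2\big)^2\le a_1^2+a_2^2
\]
to the left side, and both $a_i^2$ occur on the right. If $m_1+m_2\ge m_R$, it contributes
\[
\Big(\sum_{i:\,m_i<m_R}(1-m_i/m_R)\,a_i\Big)^2\le\sum_{i:\,m_i<m_R}a_i^2,
\]
because the coefficients are nonnegative and sum to at most $1$. Again these $a_i^2$ occur on the right. This proves~\eqref{eq:merge}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poin}}
Since $b(T)\ge q(1-\alpha)m(T)/4$, Lemma~\ref{lem:soft} gives $\E(\mathcal Lf)^2\ge\frac14q(1-\alpha)\E[f\mathcal Lf]$. So the nonzero eigenvalues of $\mathcal L$ are at least $q(1-\alpha)/4$. The event $A=\emptyset$ has positive probability, and on it every unmarked vertex of $U$ is a movable component. Hence the kernel of $\mathcal L$ consists exactly of the functions of the marked colors. Writing $\mathcal V(f)$ for the expected variance of $f$ given those colors, we get
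\[
\tfrac14q(1-\alpha)\,\mathcal V(f)\le\E\sum_{\Gamma,S}\hat f_\Gamma(S)^2/m_S .
\]
Subtracting a function of the marked colors does not change the coefficients with $m_S<\infty$. By Parseval's identity, the terms with $|T_S|>\ell$ therefore total at most $q^2\mathcal V(f)/\ell$. For $\ell\ge8q/(1-\alpha)$ this is at most half of the left side. The other terms total at most
\[
\sum_\Gamma\sum_T\E\big(f(\sigma^{T,\Gamma})-f(\sigma)\big)^2 ,
\]
where $T$ ranges over the connected subsets of $\Lambda$ with at most $\ell$ vertices, and $\sigma^{T,\Gamma}$ swaps the two colors of $\Gamma$ on $T$.

Each swap consists of at most $\ell$ changes of a single color, and each such change multiplies the probability of a configuration by at least $w^\Delta$. Each vertex lies in a number of sets $T$ bounded in terms of $d$ and $\ell$. Cauchy--Schwarz thus gives
\[
\mathcal V(f)\le C_*\sum_{v\in\Lambda}\sum_a\E\big(f(\sigma^{v,a})-f(\sigma)\big)^2 .
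\]
Applying this to functions that vanish unless the marked vertices have prescribed colors proves the proposition. \qed

\section{Concluding remarks}
The theorem does not describe what happens inside the window of width $O((q/d)^3)$. In particular it does not show that there is exactly one transition, or that it is continuous. Since (ii) and (iii) are proved by contradiction, they also do not identify the Gibbs measures. We expect that, as at low temperature~\cite{PS}, the colors split into two nearly equal groups, one favored on each sublattice.

Lemma~\ref{lem:soft} holds on every finite graph, but the step from a Poincar\'e inequality to uniqueness uses the slow growth of $\Z^d$. Our argument therefore does not decide whether $w>1-q/\Delta$ implies uniqueness on every graph of maximum degree $\Delta$.

\end{document}
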